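\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{pro}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{defin}[theorem]{Definition}
\newtheorem{remarks}[theorem]{Remarks}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\cV}{\mathcal V}
\newcommand{\cS}{\mathcal S}
\newcommand{\cN}{\mathcal N}
\newcommand{\cM}{\mathcal M}
\newcommand{\cD}{\mathcal D}
\newcommand{\cJ}{\mathcal J}
\newcommand{\pa}{\partial}
\newcommand{\na}{\nabla}
\newcommand{\ve}{\varepsilon}
\newcommand{\Lam}{\Lambda}
\newcommand{\jb}[1]{\langle #1\rangle}
\newcommand{\rRe}{\operatorname{Re}}
\newcommand{\rIm}{\operatorname{Im}}

\title{\bf On Global Attraction to Solitary Waves\\
in the Cubic Schr\"odinger Equation\\ with a Generic Potential}
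\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider the 3D defocusing cubic Schr\"odinger equation with an external potential.
For a dense $G_\delta$ set of short range potentials we prove that every finite energy
solution splits, as $t\to\pm\infty$, into a free wave and a part which converges to the
set of solitary waves. The initial state may have any mass and energy, and no symmetry is
assumed. The proof rests on explicit small perturbations of the potential which force
every solution other than a solitary wave to radiate in high multipoles. It uses Morawetz
estimates, a weighted algebra of spherical harmonic expansions, and continuation to complex time.
\end{abstract}

\section{Introduction}

This paper concerns the long-time behaviour of all finite energy solutions of the
$U(1)$-invariant equation
\begin{equation}\label{S}
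 i\dot\psi(t,x)=-\Delta\psi+V(x)\psi+|\psi|^2\psi,\qquad x\in\R^3,
\end{equation}
known as the Gross--Pitaevskii equation. The potential $V$ is real and decays faster than
$|x|^{-\alpha}$, where $1<\alpha<2$. The {\it solitary waves} are the finite energy
solutions $\phi(x)e^{i\omega t}$, and $\cS$ denotes the set of their amplitudes $\phi$.
We prove that for generic $V$ every solution in $H^1(\R^3)$ has the asymptotics
\begin{equation}\label{as}
 \psi(t)=\phi_t+e^{it\Delta}\Phi_\pm+r_\pm(t),\qquad \phi_t\in\cS,\qquad t\to\pm\infty.
\end{equation}
Here $\Phi_\pm\in H^1$, and the remainder tends to zero in the global norms $\dot H^\theta$,
$0<\theta<1$. Three features of the result should be noted.
\smallskip\\
i) The initial state need not be small, radial, localized, or close to $\cS$.\\
ii) The operator $-\Delta+V$ has infinitely many eigenvalues for generic $V$ in our class.
We do not linearize at the solitary waves, and no Fermi Golden Rule is assumed.\\
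iii) The nonlinearity is exactly cubic and acts in the whole space. Only the linear
potential is generic.
\smallskip

The question goes back to the interpretation of Bohr's transitions between quantum
stationary states as a long-time asymptotics. Buslaev, Komech, Kopylova and Stuart
\cite{BKKS} proved asymptotics of this kind near the stable solitary waves of a
Schr\"odinger equation with a point nonlinearity, and expected them to hold for any finite
energy solution. The general conjecture \cite{KKo} is that the solitary waves attract all
finite energy solutions of a generic $U(1)$-invariant equation. We establish this
attraction for \eqref{S}.

Soliton asymptotics for Schr\"odinger equations with a potential were first obtained by
Soffer and Weinstein \cite{SW1}, for small solutions. Buslaev and Perelman \cite{BP}
treated a neighbourhood of a large solitary wave. When there are several bound states,
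their superpositions should decay by the resonance mechanism found by Sigal \cite{Sig}. This was
proved for small solutions, under Fermi Golden Rule conditions, in \cite{TY,SW2,CM}.
Nakanishi \cite{Nak} treated radial solutions with small mass and large energy when there
is one bound state.

For arbitrary data, Tao \cite{T1,T2} constructed compact attractors in high dimensions; in
\cite{T2} this is done for radial solutions of defocusing equations with a potential. See
Soffer and Wu \cite{SWu} for related decompositions into a free and a localized part. The
remaining problem is to show that the localized part consists of solitary waves. Komech and
Komech \cite{KK} solved it for the Klein--Gordon equation with a point nonlinearity. There
the equation is linear away from one point, so the limit trajectories have compact time
spectrum, and the Titchmarsh theorem applies. Comech \cite{Com} showed that a compact
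spectrum would also suffice for distributed nonlinearities. However, a distributed source
may contain radiative frequencies and still emit nothing, so the absence of radiation gives
no direct bound on the spectrum. As far as we know, the attractor of \eqref{S} has not been
identified before for data of arbitrary size in the presence of bound states.

Our strategy is as follows. Morawetz estimates show that the omega-limit trajectories
belong to a class of {\it nonradiating} solutions, which is stable under limits of the
potential. By Baire's theorem it is then enough to classify nonradiating solutions for a dense
set of potentials. We give these potentials a weak repulsive tail, which makes nonradiating
solutions rapidly decaying and analytic. We also add a lacunary sum of spherical harmonics,
concentrated far from the origin.

There are two new ingredients. First, the radiation produced by the lacunary sum in the
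multipole of order $\ell$ cannot be cancelled by the nonlinear term, which is smaller by a
power of $\ell$. Hence a nonradiating solution contains no radiative frequencies at any
point. Second, an analytic solution whose time spectrum lies in a half-line has only one
frequency. This replaces the Titchmarsh theorem. The first argument is similar in spirit to
the proof that corners always scatter \cite{BPS}. The second one starts with the leading
order computation of the Painlev\'e test \cite{WTC}.

Section \ref{ndsec} collects notation and standard facts, and Section \ref{swsec} contains
the statements. Omega-limit trajectories are studied in Section \ref{omsec}. Sections
\ref{decsec}--\ref{specsec} classify the nonradiating solutions for the special potentials,
and Section \ref{assec} completes the proof. The Appendix contains a Liouville theorem for
the poles in complex time.

We do not prove that $\phi_t$ approaches a single $U(1)$-orbit, nor that $r_\pm\to0$ in the
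endpoint norms $\theta=0,1$. Genericity in spaces of faster decaying potentials also remains
open, since the repulsive tail requires $\alpha<2$.

\section{Notation and definitions}\label{ndsec}

We write $r=|x|$, $\hat x=x/r$, $\jb x=(1+r^2)^{1/2}$, and $\na_\perp=\na-\hat x\pa_r$.
The dot product on $\C^3$ is bilinear. Fix $\alpha\in(1,2)$ and $k\in\{1,2,\dots,\infty\}$.

\begin{defin}
$\cV$ is the space of real $V\in C^k(\R^3)$ such that
$\jb x^{\alpha+j}\na^jV(x)\to0$ as $x\to\infty$ for all integers $0\le j\le k$. Its topology
is given by the supremum norms of these functions.
\end{defin}

This is a Banach space for $k<\infty$ and a Fr\'echet space for $k=\infty$. The real Schwartz
functions are dense in $\cV$, and hence so are the products of $e^{-r^2/2}$ with real polynomials.
The following facts are standard, see \cite{Caz}.

\begin{theorem}\label{wp}
Let $V\in\cV$ and $\psi_0\in H^1$. Then \eqref{S} has a solution $\psi\in C_b(\R,H^1)$ with
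$\psi(0)=\psi_0$, which is unique in $L^\infty(\R,H^1)$. Mass and energy are conserved. The
norms of $\psi$ in $L^2([t,t+1],W^{1,6})$, and hence in $L^4([t,t+1],L^\infty)$, are bounded in terms
of $\|\psi_0\|_{H^1}$ and $\|V\|_{W^{1,\infty}}$.
\end{theorem}

We say that $u_n\to u$ {\it locally} if the convergence holds in $C(I,L^2(B))$ for all compact
intervals $I$ and balls $B$. Let $V_n\to V$ in $\cV$, and let $u_n$ be solutions with potentials
$V_n$, bounded in $C_b(\R,H^1)$. By the Rellich and Ascoli theorems and by uniqueness, a subsequence
converges locally to a solution with potential $V$. An {\it omega-limit trajectory} of $\psi$
is a local limit of $\psi(t_n+\cdot)$ with $t_n\to+\infty$ or $t_n\to-\infty$.
Since $\overline{\psi(-t)}$ is also a solution, we consider only $t\to+\infty$.

We will use the outgoing and incoming waves of Enss \cite{Enss}. Let $e$ be a unit vector, and
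let $p$ be a real smooth function supported in
$\{1/2\le|\xi|\le2,\ |\xi/|\xi|-e|\le1/4\}$. We call $P=p(-i\na/N)$, $N>0$, a
{\it sectorial multiplier}. The Littlewood--Paley projectors $P_N$ are finite sums of these, with
symbols $p$ independent of $N$.

\begin{lemma}\label{enss}
Let $\|\varphi\|_{L^2}=1$ and
$\operatorname{supp}\varphi\subset\{r\ge\varrho,\ \pm x\cdot e\ge0\}$, where $\varrho\ge0$.
For $\pm t\ge0$ put $d=\varrho+N|t|$. Then for every $K\ge0$
\begin{equation}\label{prop}
 \|e^{it\Delta}P\varphi\|_{L^2(r\le d/2)}+\|\jb x^{-K}e^{it\Delta}P\varphi\|_{L^2}\le C(1+d)^{-K},
\end{equation}
where $C$ depends only on $p$, $K$ and $\min(N,1)$.
\end{lemma}

\begin{proof}
For $y\in\operatorname{supp}\varphi$ and $\xi\in\operatorname{supp}p$ we have
$|y+2Nt\xi|\ge\frac35(|y|+N|t|)$. Integration by parts in $\xi$ shows that for $|x|\le d/2$ the
kernel of $e^{it\Delta}P$ is $O\big(N^3(N|y|+N^2|t|)^{-j}\big)$ for every $j$. So the first norm is
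$O((1+Nd)^{-j})$ for every $j$. The bound for the second norm follows by unitarity.
\end{proof}

\section{Solitary waves and statement of the main theorem}\label{swsec}

Let $\cS$ be the set of all $\phi\in H^1$, including $\phi=0$, which satisfy
$$
 -\omega\phi=-\Delta\phi+V\phi+|\phi|^2\phi\qquad\text{for some }\omega\in\R .
$$

\begin{theorem}\label{main}
There is a dense $G_\delta$ set $\mathcal G\subset\cV$ such that the following holds for every
$V\in\mathcal G$ and every solution $\psi\in C(\R,H^1)$ of \eqref{S}.\\
i) Every omega-limit trajectory of $\psi$ is a solitary wave $\phi(x)e^{i\omega t}$, $\phi\in\cS$.\\
ii) There exist $\Phi_\pm\in H^1$ and an $H^1$-bounded family $\phi_t\in\cS$ such that
\eqref{as} holds, with
$$
 \|r_\pm(t)\|_{\dot H^\theta}\to0,\qquad t\to\pm\infty,\qquad 0<\theta<1.
$$
\end{theorem}

\begin{remarks}
(i) By the Sobolev inequality and the decay of free waves,
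$\operatorname{dist}_{L^q(\R^3)}(\psi(t),\cS)\to0$ for $2<q<6$. If the energy is negative, then
$\int V|\psi|^2\le-c<0$, and all limiting solitary waves are nonzero.

(ii) The attraction is a nonlinear effect. Since $\alpha<2$, the potentials for which
$-\Delta+V$ has at least $n$ negative eigenvalues form an open dense subset of $\cV$.
So for generic $V$ the linear equation has localized solutions with any number of frequencies.
\end{remarks}

\begin{defin}
$\cN(V,M)$ is the set of solutions $u$ of \eqref{S} such that $\sup_t\|u(t)\|_{H^1}\le M$ and
\begin{equation}\label{NR}
 \int_{|t-t_0|\le\Lam^2}\int_{\Lam\le r\le2\Lam}|\na u|^2dx\,dt\le M\Lam^{2-\alpha},
 \qquad t_0\in\R,\quad\Lam\ge1.
\end{equation}
We call these solutions {\it nonradiating}.
\end{defin}

For comparison, a nonzero free wave makes the integral in \eqref{NR} of order $\Lam$.

Now we introduce the special potentials. Fix
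$$
 \beta\in(\alpha,2),\qquad \gamma=2/(2-\beta),\qquad s=8\gamma+2,\qquad \ell_n=2^{8^n}.
$$
Given $R\ge2$, consider the pairs $(\varrho,\zeta)$, where $4R\le\varrho\le5R$ and
$\zeta=e_1+ie_2$ with $e_1,e_2\in\R^3$ orthonormal. Choose a sequence $(\varrho_n,\zeta_n)$ which is
dense in this set and takes each of its values infinitely often. Put
\begin{equation}\label{W}
 W=\sum_{n\ge1}W_n,\qquad W_n=\ell_n^{-s}\rRe\big(\Theta_n^{\ell_n}\big),\qquad
 \Theta_n(x)=\frac{R\,\zeta_n\cdot x}{\varrho_n^2}\,e^{1-x\cdot x/\varrho_n^2}.
\end{equation}
For complex $x$ with $|\rIm x|<1/2$ and $y=|\rRe x|/\varrho_n$ we have
$|\Theta_n|\le\frac14(y+\frac14)e^{65/64-y^2}\le\frac12$, and the same is true with $\bar\zeta_n$
in place of $\zeta_n$. Thus $W$ extends holomorphically to this strip with Gaussian decay. In particular
$W$ is a Schwartz function, and for small $\delta>0$
\begin{equation}\label{Wsmall}
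 |\delta W(x)|\le\jb{\rRe x}^{-4},\qquad|\rIm x|<1/2.
\end{equation}

\begin{theorem}\label{rig}
Let $V_0=c_0\jb x^{-\beta}$ with $c_0>0$, let $V_1$ be the product of $e^{-r^2/2}$ with a real
polynomial, and let $M>0$. If $R$ is sufficiently large and $0<\delta<\delta_0(R)$, then for
\begin{equation}\label{V}
 V=V_0+V_1+\delta W
\end{equation}
every element of $\cN(V,M)$ is a solitary wave.
\end{theorem}

\section{Omega-limit trajectories}\label{omsec}

In this section $V\in\cV$ is arbitrary. If $i\dot w=-\Delta w+Uw$ in $\R^n$ with real $U$,
and $A(t,x)$ is real, the Morawetz identity reads
\begin{equation}\label{mor}
 \frac d{dt}\int\na A\cdot\rIm(\bar w\na w)=\int\na\dot A\cdot\rIm(\bar w\na w)
 +2A''(\na w,\na\bar w)-\Big(\frac12\Delta^2A+\na A\cdot\na U\Big)|w|^2 .
\end{equation}
We use it in integrated form, with $\na A$ bounded; it extends to $H^1$ solutions by approximation.

Let $\mu\ge0$ be smooth, bounded and nondecreasing, and let $\Lam(t)\ge1$ be a Lipschitz function with
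$|\dot\Lam|\le1/\Lam$. Put
$$
 \mu_\Lam=\mu(r/\Lam),\qquad \cM=\int\mu_\Lam\rIm(\bar\psi\pa_r\psi)\,dx .
$$
Since $|\pa_t\mu_\Lam|\le r\Lam^{-2}\pa_r\mu_\Lam$, formula \eqref{mor} with $\na A=\mu_\Lam\hat x$
and the Cauchy inequality give
\begin{equation}\label{mor1}
 \dot\cM\ge\int\pa_r\mu_\Lam|\pa_r\psi|^2+\frac{\mu_\Lam}r\big(2|\na_\perp\psi|^2+|\psi|^4\big)
 -(\mu_\Lam\pa_rV+E)|\psi|^2,
\end{equation}
where $E=r^2\Lam^{-4}\pa_r\mu_\Lam+\frac12|\Delta\operatorname{div}(\mu_\Lam\hat x)|$.
The next lemma combines this with an exterior version of the interaction Morawetz inequality \cite{CKSTT}.
Denote
$$
 \cD=\int_{r\ge\Lam/2}\Big(\frac\Lam{r^2}|\na\psi|^2+\frac1r|\na_\perp\psi|^2+\frac1r|\psi|^4\Big)dx .
$$

\begin{lemma}\label{J}
For every solution $\psi$ there is a bounded function $\cJ(t,\Lam)$, uniformly Lipschitz in
$\log\Lam$, such that for all $\Lam(t)$ as above
\begin{equation}\label{Jd}
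 \frac d{dt}\cJ(t,\Lam(t))\ge\cD+\int_{r\ge\Lam}|\psi|^4dx-C\Lam^{-1-\alpha}.
\end{equation}
\end{lemma}

\begin{proof}
Take $\mu(y)=0$ for $y\le1/4$ and $\mu(y)=1-1/(4y)$ for $y\ge1/2$. Then $E\le C\Lam^{-3}$, and
\eqref{mor1} gives $\dot\cM\ge c\cD-C\Lam^{-1-\alpha}$.

Next let $\chi\ge0$ be smooth, with $\chi=0$ for $r\le1/2$ and $\chi=1$ for $r\ge1$. We apply
\eqref{mor} in $\R^6$ to $w=\psi(x)\psi(y)$ with
$$
 A=\chi(x/\Lam)\chi(y/\Lam)B,\qquad B=|x-y|-|x|-|y| .
$$
To be precise, we first replace $|x-y|$ by $(|x-y|^2+\ve^2)^{1/2}$; the bounds below are uniform as $\ve\to0$.
Let $\cM_2$ be the integral on the left of \eqref{mor}. The nonlinearity contributes
$\frac12\Delta_xA\,|\psi(x)|^4|\psi(y)|^2$ and the symmetric term, and $V$ contributes $O(\Lam^{-1-\alpha})$.

Consider the remaining terms in which no derivative falls on a cutoff. The function $|x-y|$ is convex,
and $-\frac12\Delta^2|x-y|=16\pi\delta(x-y)$ in $\R^6$. So it contributes at least
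$16\pi\int_{r\ge\Lam}|\psi|^4$. The functions $|x|$ and $|y|$ are biharmonic on the support of $A$
and contribute $O(\cD)$.

Suppose that a derivative falls on $\chi(x/\Lam)$; the other case is symmetric. Then
$\Lam/2\le|x|\le\Lam$ and $|y|\ge\Lam/2$, so that
$$
 |B|\le C\Lam,\qquad|\na_yB|\le C\Lam/|y|,\qquad|\na^jB|\le C(\Lam^{1-j}+|x-y|^{1-j}),\quad j\ge1 .
$$
Such terms are $O(\Lam^{-1})$ in $A''_{xx}$ and $O(|y|^{-1})$ in $A''_{xy}$. They are
$O(\Lam^{-2})$ in $\na_x\dot A$ and $O(\Lam^{-1}|y|^{-1})$ in $\na_y\dot A$. By the Cauchy inequality they contribute
$O(\cD+\Lam^{-3})$. In $\Delta^2A$ they are $O(\Lam^{-3}+\Lam^{-1}|x-y|^{-2})$, and the same bound follows
from the Hardy inequality
$$
 \int_{\Lam/2\le|x|\le\Lam}\frac{|\psi(x)|^2}{|x-y|^2}dx
 \le C\int_{\Lam/2\le|x|\le\Lam}\big(|\na\psi|^2+\Lam^{-2}|\psi|^2\big)dx .
$$
Thus $\cJ=\cM_2+C_1\cM$ satisfies \eqref{Jd} if $C_1$ is large. Finally, $\na A$, $\mu_\Lam$ and their
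derivatives in $\log\Lam$ are bounded.
\end{proof}

\begin{cor}\label{ext}
Let $T\ge1$, $t_0\ge2T$, $\Lam_0\ge1$ and $\Lam(t)=\min\{t,\ \Lam_0^2+|t-t_0|\}^{1/2}$. Then
\begin{equation}\label{exte}
 \int_T^\infty\Big(\cD+\int_{r\ge\Lam}|\psi|^4dx\Big)dt\le\ve(T)+C\Lam_0^{1-\alpha},
\end{equation}
where $C$ and $\ve(T)$ do not depend on $t_0,\Lam_0$, and $\ve(T)\to0$ as $T\to\infty$. All omega-limit
trajectories of $\psi$ belong to $\cN(V,M)$ for some $M$.
\end{cor}

\begin{proof}
Since $\alpha>1$, inequality \eqref{Jd} shows that $\cJ(t,\sqrt t)$ has a limit as $t\to\infty$.
For the stated $\Lam$ we have $\Lam(T)=\sqrt T$ and $\Lam(t)/\sqrt t\to1$. Hence $\cJ(t,\Lam(t))$ has the
same limit, and integration of \eqref{Jd} gives \eqref{exte}.

If $t_0$ is large and $|t-t_0|\le\Lam_0^2$, then
$\cD\ge c\Lam_0^{-1}\int_{\Lam_0\le r\le2\Lam_0}|\na\psi|^2$. Replace $t_0$ by $t_n+t_0$ and let
$n\to\infty$, then $T\to\infty$. Weak lower semicontinuity gives \eqref{NR}.
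\end{proof}

\section{Decay and analyticity of nonradiating solutions}\label{decsec}

In Sections \ref{decsec}--\ref{specsec} the potential is \eqref{V}, the bound \eqref{Wsmall} holds,
and $u\in\cN(V,M)$.

\begin{pro}\label{sch}
All functions $\jb x^K\na_{t,x}^ju$ are bounded on $\R\times\R^3$. The bounds depend on
$K,j,M,V_0,V_1$, but not on $R$, $\delta$ or $u$.
\end{pro}

\begin{proof}
{\it Step i)} Let $K\ge5$ be odd. In \eqref{mor1} take $\mu(y)=y^K$ for $y\le1$, $\mu$ constant for $y\ge2$, and
$\Lam=(\Lam_0^2+|t-t_0|)^{1/2}$. Then $E\le C\mu_\Lam r^{-3}$. On the other hand,
$-\pa_rV\ge cr^{-1-\beta}$ for $r\ge r_0$, uniformly under \eqref{Wsmall}. Since $\beta<2$, we obtain
\begin{equation}\label{mor2}
 \dot\cM\ge c\int\mu_\Lam\jb x^{-3}|u|^2dx-C\Lam^{-K}.
\end{equation}
We claim that the mean value of $|\cM|$ over $T\le|t-t_0|\le2T$ tends to zero as $T\to\infty$.
For these $t$ and small $\ve>0$,
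$$
 |\cM|\le C\ve^K+C\|\na u\|_{L^2(\ve\sqrt T<r<T/\ve)}+C\|u\|_{L^2(r>T/\ve)} .
$$
Summing \eqref{NR} over dyadic radii, we see that the mean square of the second term is at most
$C_\ve(T^{1-\alpha}+T^{-\alpha/2})$. The mass with a smooth cutoff at radius $T/\ve$ has time derivative
$O(\ve/T)$, so the square of the third term is at most $o(1)+C\ve$. This proves the claim.

Hence \eqref{mor2} can be integrated over $\R$ without boundary terms. This gives
$$
 \int_{t_0}^{t_0+1}\int_{\Lam_0\le r\le2\Lam_0}|u|^2dx\,dt\le C_K\Lam_0^{5-K}.
$$
Smoothly localized masses are uniformly Lipschitz in $t$, and $K$ is arbitrary. Therefore
$\jb x^Ku\in L^\infty(\R,L^2)$ for all $K$.

{\it Step ii)} Let $w$ be continuous in $t$ and have the decay just stated, and let $(i\pa_t+\Delta)w=f$.
Then for $N\ge1$ and $K\ge0$
\begin{equation}\label{gain}
 \sup_t\|\jb x^KP_Nw(t)\|_{L^2}\le CN^{-1/2}\sup_t\|\jb x^{K+\beta}f\|_{L^2([t,t+1]\times\R^3)} .
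\end{equation}
Indeed, take $P,\varphi$ as in Lemma \ref{enss} and put $\varphi_t=e^{i(t-t_0)\Delta}P\varphi$.
The scalar product $(w(t),\varphi_t)$ has derivative $-i(f,\varphi_t)$, and it tends to zero as $t\to\pm\infty$,
with the sign of the lemma. Apply \eqref{prop} and the Cauchy inequality on unit time intervals. We find that
$|(Pw(t_0),\varphi)|$ is at most $(1+\varrho)^{1-K-\beta}$ times the right side of \eqref{gain}.
Since $\beta>1$, we can sum over $\varrho=0,1,2,4,\dots$, over both signs and over the sectors.

{\it Step iii)} Write $u\in\mathcal H^\theta$ if $\jb x^Ku\in L^\infty(\R,H^{\theta'})$ for all $K$ and all
$\theta'<\theta$. By interpolation with Step i), it suffices to check this for $K=0$. In particular
$u\in\mathcal H^1$. By the $L^4L^\infty$ bound of Theorem \ref{wp}, the function $f=Vu+|u|^2u$ is
uniformly bounded in $L^2([t,t+1],H^1)$, and $\jb x^Kf$ is uniformly bounded in $L^2([t,t+1],L^2)$.
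Interpolating and applying \eqref{gain} to $\jb\na^{\theta'}u$, $\theta'<1$, we get $u\in\mathcal H^{3/2}$.
For $\theta\ge3/2$ the space $\mathcal H^\theta$ is an algebra, so \eqref{gain} improves $u\in\mathcal H^\theta$ to
$u\in\mathcal H^{\theta+1/2}$. The time derivatives are estimated from the equation.
\end{proof}

The gain in \eqref{gain} also yields analyticity; compare \cite{HR} for compact invariant sets of
other evolution equations.

\begin{pro}\label{an}
For some $\rho>0$ the functions $u$ and $\bar u$ extend from $\R\times\R^3$ to bounded holomorphic
functions in $\{|\rIm t|<2\rho,\ |\rIm x|<2\rho\}$.
\end{pro}

\begin{proof}
Put $\|w\|_{(K)}=\sup_t\|\jb x^Kw(t)\|_{H^2}$. Let $w$ be any derivative of $u$, let
$g=(i\pa_t+\Delta)w$, and let $\pa$ be one of $\pa_t,\pa_{x_i}$. We use \eqref{gain} for the high
frequencies of $\pa w$, and the equation for the low frequencies. For every $\ve>0$ this gives
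\begin{equation}\label{an1}
 \|\pa w\|_{(1)}\le\ve\|\pa g\|_{(1+\beta)}+C_\ve\big(\|w\|_{(1)}+\|g\|_{(1+\beta)}\big).
\end{equation}
Moreover $\|w_1w_2w_3\|_{(1+\beta)}\le C\prod\|w_i\|_{(1)}$, and $V$ is holomorphic and
$O(\jb{\rRe x}^{-\beta})$ in a strip.

Let $j!\,a_j$ be the largest norm $\|\cdot\|_{(1)}$ of a partial derivative of $u$ of order $j$, and form
the formal series $A(z)=\sum a_jz^j$. By the Leibniz rule, the analogous series for $Vu+|u|^2u$ in the norm
$\|\cdot\|_{(1+\beta)}$ is majorized by $B(z,A)=C\big(A/(1-Cz)+A^3\big)$. By \eqref{an1}, coefficientwise,
$$
 A'\le\ve\frac d{dz}B(z,A)+C_\ve\big(A+B(z,A)\big).
$$
Choose $\ve$ with $\ve\,\pa_AB(0,a_0)\le1/2$. By induction on $j$, the series $A$ is majorized by the solution of the
corresponding differential equation with initial value $a_0$. This solution is analytic at $z=0$.
Hence $a_j\le C^{j+1}$.
\end{proof}

\section{Bounds for the multipoles}\label{mulsec}

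Let $g_\ell(t,x)$ be the projection of $g(t,x)$ onto the spherical harmonics of degree $\ell$ in $\hat x$.
We will show that $u_\ell$ decays like $(R/r)^\ell$, as it would for a harmonic function outside the ball of radius $R$.
For $L\in[1,\infty]$ put $a_\ell=\min(\ell,L)$ and
$$
 [g](r)=\sup_{t_0}\|g(\cdot,r\,\cdot)\|_{H^1([t_0,t_0+1],\,L^2(S^2))},
$$
$$
 N_\ell^K(g)=\sup_{r\ge R}r^K(r/R)^{a_\ell}[g_\ell](r),\qquad
 \|g\|_{m,K}=\sum_{\ell\ge0}\jb\ell^mN_\ell^K(g).
$$
These norms are invariant under complex conjugation. In the next two lemmas the constants do not depend
on $R$, $L$, $\ell$ and $\delta$.

\begin{lemma}\label{alg}
If $m\ge2$ and $K=K_1+K_2=K_3+K_4$, then
$$
 \|fg\|_{m,K}\le C_m\big(\|f\|_{2,K_1}\|g\|_{m,K_2}+\|f\|_{m,K_3}\|g\|_{2,K_4}\big).
$$
\end{lemma}

\begin{proof}
Let $i\le j$. The product $f_ig_j$ contains only the $2i+1$ degrees $\ell\in[j-i,j+i]$. For these,
$a_\ell\le a_i+a_j$ and $\jb\ell\le2\jb j$. Since
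$\|f_i\|_{L^\infty(S^2)}\le C\jb i^{1/2}\|f_i\|_{L^2(S^2)}$ and $H^1(0,1)$ is an algebra,
$[f_ig_j]\le C\jb i^{1/2}[f_i][g_j]$. Summation gives the first term, and the case $i>j$ gives the second.
\end{proof}

Let $\chi(r)$ be a smooth cutoff at scale $R$, equal to $0$ for $r\le2R/3$ and to $1$ for $r\ge R$. Then
\begin{equation}\label{cut}
 (i\pa_t+\Delta-V_0)(\chi u)=f,\qquad f:=\chi(V_1+\delta W+|u|^2)u+[\Delta,\chi]u .
\end{equation}
By Proposition \ref{sch}, for every $j$,
\begin{equation}\label{el}
 \epsilon_\ell:=\sup_{R/2\le r\le R}r^{11}[f_\ell](r)\le C_j(R\jb\ell)^{-j}.
\end{equation}

\begin{lemma}\label{lin}
There are $R_0$ and $L_0$ such that for $R\ge R_0$, $L\ge L_0$ and all $\ell$,
\begin{align}
 N_\ell^7(u)&\le C\jb\ell^{8\gamma}\big(N_\ell^{11}(f)+\epsilon_\ell\big),\label{L1}\\
 N_\ell^{-3}(u)&\le C\jb{a_\ell}^{-1}\big(N_\ell^{11}(f)+\epsilon_\ell\big).\label{L2}
\end{align}
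\end{lemma}

The first estimate gives decay in $r$ at the cost of a power of $\ell$. The second one gains a power of $\ell$.

\begin{proof}
{\it Step i)} Put $\sigma=\log(r/R)$, $\nu=\ell+1/2$, $a=a_\ell$ and $F=N_\ell^{11}(f)+\epsilon_\ell$.
Primes denote derivatives in $\sigma$, and $\|\cdot\|$ is the norm of $L^2(dt\,d\sigma\,d\hat x)$.
The function $w=r^{1/2}\chi u_\ell$ satisfies
\begin{equation}\label{rad}
 ir^2\dot w+w''-(\nu^2+r^2V_0)w=r^{5/2}f_\ell .
\end{equation}
Let $\varphi=a\sigma+\eta(t,\sigma)$, with $\eta$ to be chosen, and put $h=e^\varphi w$,
$g=e^\varphi r^{5/2}f_\ell$. Then
$$
 ir^2\dot h+h''-2\varphi'h'-(\nu^2+r^2V_0-\varphi'^2+\varphi'')h-ir^2\dot\eta h=g .
$$
Multiply by $\overline{h+h'}$, integrate, and take the real part. The first term drops out, because it
equals $\rRe\int i\pa_t(rh)\,\overline{(rh)'}=0$. We obtain
\begin{equation}\label{vir}
 \int(1+2\varphi')|h'|^2+q|h|^2-r^2|\dot\eta||h||h'|\le\|g\|\big(\|h\|+\|h'\|\big),
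\end{equation}
$$
 q=\nu^2-\varphi'^2+\varphi'\varphi''-\tfrac12\varphi'''-\tfrac12r^3\pa_rV_0 .
$$
Here $-\frac12r^3\pa_rV_0\ge cr^{2-\beta}$. Both weights $e^\varphi$ chosen below are $O(r^C\jb{t-t_0}^{-1})$ for
fixed $\ell$, so the integrations by parts are justified by Proposition \ref{sch}. The same inequality holds
for $\dot u,\dot f$ in place of $u,f$. We will also use that
$\sup_\sigma\|h\|^2_{L^2(dt\,d\hat x)}\le2\|h\|\|h'\|$.

{\it Step ii)} Put $\lambda=\jb\ell^\gamma$ and
$$
 \eta=7\log\Big(1+\frac r\lambda\Big)-\frac12\log\Big(1+\frac{(t-t_0)^2}{(r^2+\lambda^2)^2}\Big).
$$
Then $\eta'\ge0$ and $r^2|\dot\eta|\le1/2$. Also
$|\eta'|+|\eta''|+|\eta'''|\le C\min(1,r/\lambda)\le Cr^{1/\gamma}/\jb\ell$. Since $a\le\nu$, this gives
$q\ge cr^{2-\beta}-Cr^{1/\gamma}\ge1$ for $r\ge R/2$, if $R$ is large. By \eqref{vir},
$\|h\|+\|h'\|\le C\|g\|$. Further,
$$
 \|g\|^2\le CF^2\int_{r\ge R/2}r^{14}(r^2+\lambda^2)r^5r^{-22}d\sigma\le C\lambda^2F^2 .
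$$
Since $e^\eta\ge c(r/\lambda)^7$ for $|t-t_0|\le1$, we obtain \eqref{L1}.

{\it Step iii)} Now put
$$
 \eta=-\log r-\tfrac12\log\big(r^4+(t-t_0)^2\big),\qquad \vartheta=r^4/\big(r^4+(t-t_0)^2\big).
$$
Then $\eta'=-1-2\vartheta$, $\eta''=-8\vartheta(1-\vartheta)$, $|\eta'''|\le C$ and $r^2|\dot\eta|\le1/2$. Hence
$$
 q\ge a\big(2+4\vartheta-8\vartheta(1-\vartheta)\big)-C\ge\tfrac32a-C,\qquad1+2\varphi'\ge2a-5 .
$$
If $a\ge L_0$ with $L_0$ large, \eqref{vir} gives $\|h\|+\|h'\|\le Ca^{-1}\|g\|\le Ca^{-1}F$.
Since $e^\eta\ge cr^{-3}$ for $|t-t_0|\le1$, we obtain \eqref{L2}. If $a<L_0$, then $\ell<L_0$, and
\eqref{L2} follows from \eqref{L1}.
\end{proof}

The function $W_n$ has pure degree $\ell_n$. We have
\begin{equation}\label{Th}
 \frac rR\,\Theta_n=\frac{r^2}{\varrho_n^2}\,e^{1-r^2/\varrho_n^2}\,\zeta_n\cdot\hat x,\qquad
 \Big|\frac rR\,\Theta_n\Big|\le1,\qquad\|(\zeta_n\cdot\hat x)^\ell\|_{L^2(S^2)}\le C\ell^{-1/4}.
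\end{equation}
Therefore, for all $L\le\infty$,
\begin{equation}\label{Wn}
 \|W_n\|_{m,14}\le C_{R,m}\,\ell_n^{m-s-1/4},\qquad\|W\|_{s,14}\le C_R .
\end{equation}
The potential $V_1$ contains finitely many degrees and has Gaussian decay. So $\|V_1\|_{s+1,14}\to0$ as
$R\to\infty$, uniformly in $L$.

\begin{pro}\label{mult}
Let $R$ be sufficiently large and $0<\delta<\delta_0(R)$. Then, with $L=\infty$,
\begin{equation}\label{mb}
 \|u\|_{s+1,-3}<\infty,\qquad\|(V_1+|u|^2)u\|_{s+1,11}<\infty .
\end{equation}
\end{pro}

\begin{proof}
Let $X(L)=\|u\|_{2,7}+\|u\|_{s,-3}$. By Proposition \ref{sch}, $X$ is finite and continuous on $[L_0,\infty)$,
and $X(L_0)\le C/R$. Lemma \ref{alg} gives, for $m\ge2$,
\begin{equation}\label{tame}
 \||u|^2u\|_{m,11}\le C\|u\|_{2,7}^2\|u\|_{m,-3},\qquad\|Uu\|_{m,11}\le C\|U\|_{m,14}\|u\|_{m,-3}.
\end{equation}
Since $s=8\gamma+2$, Lemma \ref{lin} and \eqref{el} imply
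$$
 X\le C\big(R^{-1}+\|V_1+\delta W\|_{s,14}X+X^3\big).
$$
Choose $R$ large, and then $\delta$ small. By continuity, $X(L)\le C/R$ for all $L$, and the bound passes to $L=\infty$
by monotone convergence. The choices of $R$ and $\delta$ do not depend on $u\in\cN(V,M)$.

Now $\|f\|_{s,11}<\infty$ with $L=\infty$, so \eqref{L2} gives the first bound in \eqref{mb}.
The second one follows from \eqref{tame} with $m=s+1$.
\end{proof}

\section{Absence of radiative frequencies}\label{freqsec}

We fix $R$ and $\delta$ as in Proposition \ref{mult}, and take $L=\infty$. Constants may now depend on
$R$, $\delta$ and $u$. Note that \eqref{mb} holds with the index $s+1$, while $\|W\|_{s+1,14}=\infty$.
Free waves contain only the harmonics $e^{i\tau t}$ with $\tau\le0$, and we show that $u$ contains none with $\tau<0$.

\begin{pro}\label{pos}
For every $x\in\R^3$ the Fourier transform $\int e^{-i\tau t}u(t,x)\,dt$ is supported in $\tau\ge0$.
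\end{pro}

\begin{proof}
Fix $b\in C_0^\infty(-\infty,0)$ and put
$$
 \check b(t)=\int b(\tau)e^{i\tau t}d\tau,\qquad u_b(x)=\int u(t,x)\overline{\check b(t)}\,dt .
$$
We must prove that $u_b=0$.

{\it Step i)} We construct test solutions. For $\tau\in\operatorname{supp}b$ and $\nu=\ell+1/2$, let
$y(\tau,\sigma)$ solve
$$
 y''+2\nu y'+Qy=0,\qquad Q=-\tau r^2-r^2V_0,\qquad y=1,\ \ y'=0\quad\text{at }r=R/2 .
$$
Equivalently,
$$
 y(\sigma)=1-\int_{-\log2}^\sigma\frac{1-e^{-2\nu(\sigma-\sigma_1)}}{2\nu}\,(Qy)(\sigma_1)\,d\sigma_1 .
$$
Hence $y-1$, $y'$ and their $\tau$-derivatives are $O(1/\ell)$ for bounded $r\ge R/2$. For large $r$ we have
$Q\asymp r^2$ and $Q'\le3Q$. So $\mathcal E=y'^2+Qy^2$ satisfies $\mathcal E'=-4\nu y'^2+Q'y^2\le3\mathcal E$, and
$|y|\le Cr^{1/2}$. The function $\pa_\tau y$ solves the same equation with the source $r^2y$, and the same
energy estimate gives $|\pa_\tau y|\le Cr^{3/2}$. These bounds are uniform in $\ell$.

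Let $\zeta$ be one of the vectors $\zeta_n$. By \eqref{rad}, the function
$$
 \Psi=(r/R)^\ell(\zeta\cdot\hat x)^\ell\,\Gamma(t,r),\qquad\Gamma=\int b(\tau)y(\tau,\sigma)e^{i\tau t}d\tau,
$$
solves $(i\pa_t+\Delta-V_0)\Psi=0$ for $r>R/2$. The $L^1_t$ norm of $\Gamma$ is bounded by the $H^1_\tau$ norm of $by$.
Thus $\|\Gamma\|_{L^1_t}\le Cr^{3/2}$, and $\|\Gamma-\check b\|_{L^1_t}\to0$ as $\ell\to\infty$, locally uniformly in $r$.

For fixed $\ell$, the $L^1_t$ norms of $\Psi$ and of its derivatives grow polynomially in $r$. By Proposition \ref{sch} we may
integrate by parts in \eqref{cut}, and obtain
\begin{equation}\label{zero}
 \iint f\,\overline\Psi\,dx\,dt=0 .
\end{equation}
Write $I(g)=\iint_{r\ge R}g\overline\Psi\,dx\,dt$. Only $g_\ell$ contributes to this integral, so \eqref{Th} gives
\begin{equation}\label{Ig}
 |I(g)|\le C\ell^{-1/4}N_\ell^{11}(g)\le C\ell^{-s-5/4}\|g\|_{s+1,11}.
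\end{equation}

{\it Step ii)} Fix $j\in\mathbb Z$ and a value $(\varrho,\zeta)$ of our sequence. Let $n\to\infty$ along the indices
with $(\varrho_n,\zeta_n)=(\varrho,\zeta)$, and take $\ell=\ell_n+j$. We estimate all terms of \eqref{zero} except
$\delta I(W_nu)$.

The region $r\le R$ contributes $O(\ell^{-s-2})$ by \eqref{el}. By \eqref{mb} and \eqref{Ig},
$$
 I\big((V_1+|u|^2)u\big)=O(\ell^{-s-5/4}).
$$
By \eqref{Wn}, \eqref{tame} and the relation $\ell_{n-1}=\ell_n^{1/8}$,
$$
 \sum_{m<n}|I(W_mu)|\le C\ell^{-s-5/4}\sum_{m<n}\ell_m^{3/4}\le C\ell^{-s-9/8}.
$$
For $m>n$ we have $\ell\le\ell_m/2$, so $(r/R)^\ell|W_m|\le|\Theta_m|^{\ell_m/2}$ by \eqref{Th}. Since $|\Theta_m|\le1/2$,
these terms are $O(2^{-\ell_m/2})$. Therefore \eqref{zero} implies
\begin{equation}\label{small}
 I(W_nu)=o(\ell_n^{-s-1}).
\end{equation}

{\it Step iii)} Now we compute this integral. Write $\zeta\cdot\hat x=e^{i\phi}\cos\kappa$, where $\phi$ and $\kappa$ are
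the longitude and the latitude. By \eqref{Th},
$$
 I(W_nu)=\frac{\ell_n^{-s}}2\int_{r\ge R}\Big(\frac{r^2}{\varrho^2}e^{1-r^2/\varrho^2}\cos^2\kappa\Big)^{\ell_n}
 \Big(\frac{r\cos\kappa}R\Big)^je^{-ij\phi}\big(1+e^{-2i\ell_n\phi}\big)\Big(\int u\overline\Gamma\,dt\Big)dx .
$$
The first bracket has the nondegenerate maximum $1$ at $r=\varrho$, $\kappa=0$. The Laplace method in $(r,\kappa)$ and the
Riemann--Lebesgue lemma in $\phi$ give
$$
 \ell_n^{s+1}I(W_nu)\to c\int_0^{2\pi}u_b(\varrho e_1\cos\phi+\varrho e_2\sin\phi)\,e^{-ij\phi}d\phi,\qquad c>0 .
$$
By \eqref{small}, the limit vanishes for every $j$. So $u_b=0$ on this circle. Such circles are dense in the shell
$4R\le r\le5R$, and $u_b$ is real analytic by Proposition \ref{an}. Hence $u_b=0$ in $\R^3$.
\end{proof}

\section{Reduction to one frequency}\label{specsec}

Here we prove Theorem \ref{rig}. We may assume that $u\not\equiv0$. Let $\Omega=\{x\in\C^3:|\rIm x|<\rho\}$, where
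$\rho<1/4$ is given by Proposition \ref{an}.

\subsection{Continuation to complex time}

A bounded function on $\R$ with spectrum in $[0,\infty)$ is the boundary value of a function in $H^\infty$, the space of
bounded holomorphic functions in the upper half-plane. By the identity theorem, Proposition \ref{pos} holds also for complex
$x$ with $|\rIm x|<2\rho$. Using the Poisson integral and the Cauchy estimates, we see that
$$
 u\qquad\text{and}\qquad g:=(i\pa_t+\Delta-V)u
$$
extend to bounded holomorphic functions in $\{\rIm t>-\rho\}\times\Omega$.

Let $v$ be the holomorphic extension of $\bar u$ to $\{|\rIm t|<\rho\}\times\Omega$. There $g=u^2v$. So the formula
$v=g/u^2$ continues $v$ meromorphically to $\{\rIm t>-\rho\}\times\Omega$, and
\begin{equation}\label{uv}
 \frac{(i\pa_t+\Delta-V)u}u=uv=\frac{(-i\pa_t+\Delta-V)v}v .
\end{equation}
The polar set $Z$ of $v$ is either empty or a complex hypersurface. It is closed and lies in $\{\rIm t\ge\rho\}$.

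\begin{lemma}\label{pole}
Let $T(x)$ be holomorphic in a ball in $\Omega$, and suppose that its graph lies in $Z$. Then
$\na T\cdot\na T\equiv0$, and $T$ is not constant.
\end{lemma}

\begin{proof}
Put $z=t-T(x)$. Near a generic point of the graph, $u=z^mu_0$ and $v=z^{-n}v_0$, where $m\ge0$ and $n\ge1$ are integers,
and $u_0,v_0$ are holomorphic and nonvanishing. Put $\varkappa=\na T\cdot\na T$. The left and right sides of \eqref{uv} are
$$
 m(m-1)\varkappa z^{-2}+O(z^{-1}),\qquad n(n+1)\varkappa z^{-2}+O(z^{-1}).
$$
If $\varkappa\not\equiv0$, then $uv$ has a double pole, so $m=n-2$. But then $m(m-1)<n(n+1)$, a contradiction.

If $T$ is constant, the two sides are $imz^{-1}+O(1)$ and $inz^{-1}+O(1)$. Then $m=n$, so $uv$ is holomorphic.
This contradicts $n\ge1$.
\end{proof}

By Lemma \ref{pole} and Theorem \ref{liou} of the Appendix, $Z$ has no points with real $x$. Thus
$v(\cdot,x)$ is holomorphic in $\rIm t>-\rho$ for every $x\in\R^3$.

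\subsection{Proof of Theorem \ref{rig}}

Let $\omega\ge0$ be the infimum of the union of the time spectra of $u(\cdot,x)$, $x\in\R^3$. For every $n$ there is
$b\in C_0^\infty(-\infty,\omega+1/n)$ for which the real analytic function $u_b$ does not vanish identically.
Hence, for almost every $x$, the infimum of the spectrum of $u(\cdot,x)$ equals $\omega$. Fix such an $x$ and put
$$
 \tilde u=e^{-i\omega t}u,\qquad\tilde g=e^{-i\omega t}g,\qquad\tilde v=e^{i\omega t}v=\tilde g/\tilde u^2 .
$$
Since $g$ is obtained from $u$ by a linear operator with coefficients independent of $t$, its spectrum also lies in
$[\omega,\infty)$. So $\tilde u,\tilde g\in H^\infty$.

We use the canonical factorization in $H^\infty$, see \cite[Ch.~II]{Gar}. The function $\tilde u$ is analytic across $\R$,
so its singular inner factor is $e^{ict}$ with $c\ge0$. The choice of $x$ gives $c=0$. Thus $\tilde u=BO$, where $B$ is a
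Blaschke product and $O$ is outer. Since $\tilde v$ has no poles, $B^2$ divides $\tilde g$. Therefore $\tilde v$ is the
quotient of an $H^\infty$ function by an outer function. It is bounded on $\R$, so $\tilde v\in H^\infty$ by Smirnov's theorem.

On the real line $\tilde v=\overline{\tilde u}$. Hence the spectrum of the bounded function $\tilde u$ is $\{0\}$, and
$\tilde u$ does not depend on $t$. This holds for almost every $x$, so $u(t,x)=e^{i\omega t}u(0,x)$. \qed

\section{Soliton asymptotics}\label{assec}

Here we deduce Theorem \ref{main} from Theorem \ref{rig}.

\subsection{The generic set}

For a solution $u$ put
$$
 \mathcal I(u)=\int e^{-|t|-|t'|-|x|-|x'|}\,\big|u(t+t',x)u(0,x')-u(t,x)u(t',x')\big|\,dt\,dt'dx\,dx' .
$$
This functional vanishes on solitary waves. Conversely, if $\mathcal I(u)=0$ and $u\not\equiv0$, then $u(t)=c(t)u(0)$, where
$c$ is continuous, $|c|=1$, and $c(t+t')=c(t)c(t')$. So $u$ is a solitary wave. Moreover, $\mathcal I$ is continuous under local
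convergence of $H^1$-bounded solutions. For $M=1,2,\dots$ let
$$
 \mathcal B_M=\{V\in\cV:\ \mathcal I(u)\ge1/M\ \text{ for some }u\in\cN(V,M)\}.
$$
This set is closed, by the compactness stated after Theorem \ref{wp} and by weak lower semicontinuity in \eqref{NR}.
The potentials $V_1$ are dense in $\cV$, and $c_0\jb x^{-\beta}\to0$ in $\cV$ as $c_0\to0$, because $\beta>\alpha$.
Also $\delta W\to0$ in $\cV$ as $\delta\to0$. So Theorem \ref{rig} shows that the complement of $\mathcal B_M$ is dense.
By Baire's theorem,
$$
 \mathcal G=\cV\setminus\bigcup_M\mathcal B_M
$$
is a dense $G_\delta$ set. The classes $\cN(V,M)$ increase with $M$, so for $V\in\mathcal G$ every nonradiating solution is a solitary wave.
Together with Corollary \ref{ext}, this proves part i).

\subsection{The dispersive wave}

Put $f=V\psi+|\psi|^2\psi$. Since $\alpha>1$, this function is bounded in $L^{q'}$ for some $q>6$, where $1/q+1/q'=1$.
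For Schwartz $\varphi$ the norm $\|e^{it\Delta}\varphi\|_{L^q}$ is integrable in $t$. By the Duhamel formula,
$e^{-it\Delta}\psi(t)$ therefore has a weak limit $\Phi_+$ in $H^1$. Let $z(t)=\psi(t)-e^{it\Delta}\Phi_+$.

\begin{lemma}\label{loc}
For every sectorial multiplier $P$,
$$
 \lim_{\varrho\to\infty}\limsup_{t_0\to\infty}\|Pz(t_0)\|_{L^2(r\ge\varrho)}=0 .
$$
\end{lemma}

\begin{proof}
Take $T,\Lam_0,\Lam(t)$ as in Corollary \ref{ext} and $\varphi$ as in Lemma \ref{enss}. Put
$\varphi_t=e^{i(t-t_0)\Delta}P\varphi$ and $d=\varrho+N|t-t_0|$. If $\varrho$ is large in terms of $\Lam_0$ and $N$, then
$\Lam(t)\le d/2$. For $t\ge T$ with $\pm(t-t_0)\ge0$, estimate \eqref{prop} gives
$$
 \Big|\frac d{dt}(z(t),\varphi_t)\Big|=|(f,\varphi_t)|\le Cd^{-\alpha}+\|\psi\|^3_{L^4(r\ge\Lam)}\|\varphi_t\|_{L^4}.
$$
By the Strichartz and Bernstein inequalities, $\|\varphi_t\|_{L^4(\R\times\R^3)}\le C_N$.

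For the sign $+$ we integrate over $[t_0,\infty)$; here $(z(t),\varphi_t)\to0$ as $t\to\infty$ by the definition of $\Phi_+$.
For the sign $-$ we integrate over $[T,t_0]$; here $(z(T),\varphi_T)\to0$ as $t_0\to\infty$, uniformly in $\varphi$, by
\eqref{prop}. In both cases \eqref{exte} and the H\"older inequality give
$$
 \limsup_{t_0\to\infty}\,\sup_\varphi|(Pz(t_0),\varphi)|\le C\varrho^{1-\alpha}+C\big(\ve(T)+\Lam_0^{1-\alpha}\big)^{3/4}.
$$
It remains to let $\varrho\to\infty$, and then $T,\Lam_0\to\infty$.
\end{proof}

Let $V\in\mathcal G$ and $t_n\to\infty$. By part i), along a subsequence $\psi(t_n)$ converges weakly in $H^1$ to some
$\phi\in\cS$, and so does $z(t_n)$. By Lemma \ref{loc} and the Rellich theorem, $P_Nz(t_n)\to P_N\phi$ in $L^2$ for every dyadic $N$.
Since $z$ is bounded in $H^1$, it follows that $z(t_n)\to\phi$ in $\dot H^{1/2}$.

Hence there are $\phi_t\in\cS$, with $\|\phi_t\|_{H^1}\le\sup_t\|\psi(t)\|_{H^1}$, such that $r_+(t)=z(t)-\phi_t\to0$ in
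$\dot H^{1/2}$. Interpolation with the bounds in $L^2$ and $\dot H^1$ gives all $\theta\in(0,1)$.
This completes the proof of Theorem \ref{main}. \qed

\appendix
\section{A Liouville theorem for the poles}

\begin{theorem}\label{liou}
Let $\Omega\subset\C^3$ be an open set containing $\R^3$. Let $Z$ be a closed complex hypersurface in $\C\times\Omega$, contained in
$\{\rIm t\ge0\}$. Suppose that every holomorphic function $T$ on a ball whose graph lies in $Z$ is nonconstant and satisfies
$\na T\cdot\na T=0$. Then $Z$ has no point $(t,x)$ with $x\in\R^3$.
\end{theorem}

The idea is that the real part of such a $T$ satisfies a two-dimensional Laplace equation, in a plane containing its gradient.
So the planar proof of the Liouville theorem applies.

\begin{proof}
{\it Step i)} Define
$$
 H(x)=\max\{-\log|t+i|:\ (t,x)\in Z\}\in[-\infty,0],\qquad x\in\Omega,
$$
with $\max\emptyset=-\infty$. The set $Z$ contains no line $\C\times\{x\}$, so it meets each such line in a discrete set.
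By the Weierstrass preparation theorem, $Z$ is locally the zero set of a monic polynomial in $t$. Its roots depend continuously on $x$, and
are holomorphic outside a proper analytic subset $\Sigma$. Hence $e^H$ is continuous.

Near a point where $H$ is finite, and outside $\Sigma$, the function $H$ is locally the maximum of finitely many functions $\rRe G$,
where $G=-\log(T+i)$. Being continuous, $H$ is plurisubharmonic across $\Sigma$ as well. Note that $\Sigma$ has measure zero in $\C^3$, and
$\Sigma\cap\R^3$ is nowhere dense in $\R^3$.

Each $G$ satisfies $\na G\cdot\na G=0$. Differentiating, we get $G''\na G=0$. Write $\na G=\xi_1+i\xi_2$ with
$\xi_1,\xi_2\in\R^3$, and multiply the last identity by $\xi_1-i\xi_2$. We obtain
\begin{equation}\label{null}
 |\xi_1|=|\xi_2|,\qquad\xi_1\cdot\xi_2=0,\qquad\rRe G''(\xi_1,\xi_1)+\rRe G''(\xi_2,\xi_2)=0 .
\end{equation}

{\it Step ii)} To avoid $\Sigma$ we use a variant of Jensen's lemma \cite[Lemma A.3]{CIL}. Let $K$ be continuous in a
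neighbourhood of a closed ball $B\subset\R^6$, with $\Delta K\ge-C$ and $\max_BK>\max_{\pa B}K$. For small $\eta>0$, let $\mathcal K$
be the set of points at which $K(z)-p\cdot z$ attains its maximum over $B$, for some $|p|\le\eta$. Then $\mathcal K$ lies in the interior of $B$
and has positive measure.

Indeed, if $K$ is smooth, then $\na K$ maps $\mathcal K$ onto the ball $|p|\le\eta$, and $-C\le K''\le0$ on $\mathcal K$.
So $|\mathcal K|\ge c(\eta/C)^6$. In general we apply this to mollifications $K_n\to K$ and note that
$\limsup\mathcal K_n\subset\mathcal K$.

{\it Step iii)} Fix $x_1\in\R^3$, $\varrho>0$, $\ve>0$, and a real number $h$ such that $H(x)\le h$ for real $x$ with
$|x-x_1|\le\varrho$. We claim that
\begin{equation}\label{bar}
 H(x)\le\Xi(x):=h+\ve\log\Big(1+\log\frac{|x-x_1|}\varrho\Big),\qquad x\in\R^3,\quad|x-x_1|\ge\varrho .
\end{equation}
Otherwise $H-\Xi$ has a positive maximum at some $x_0\in\R^3$ with $|x_0-x_1|>\varrho$, because $H\le0$ and $\Xi\to\infty$.
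As a function of $r=|x-x_1|$, $\Xi$ satisfies $\Xi_r>0$ and $\Xi_{rr}+\Xi_r/r<0$. Put $\Xi_1=\Xi+|x-x_0|^4$.
By continuity there are a ball $B\subset\C^3$ centred at $x_0$ and $\eta>0$ such that
\begin{equation}\label{neg}
 \Xi_1''(x)(\xi_1,\xi_1)+\Xi_1''(x)(\xi_2,\xi_2)<0
\end{equation}
whenever $x+iy\in B$, $|\xi_1-\na\Xi_1(x)|\le\eta$, $|\xi_2|=|\xi_1|$ and $\xi_1\cdot\xi_2=0$. We take $B$ so small that $H$ is finite
in its neighbourhood.

On $B\cap\R^3$ the function $H-\Xi_1$ has a strict maximum at $x_0$. So, for large $\lambda$, the function
$$
 K(x+iy)=H(x+iy)-\Xi_1(x)-\lambda|y|^2
$$
satisfies the assumptions of Step ii). Decreasing $\eta$ if necessary, choose a point of $\mathcal K\setminus\Sigma$. At this point
$H=\rRe G$ for some branch $G$, and $H\ge\rRe G$ nearby. Differentiating in the real directions $x$, we get
$|\rRe\na G-\na\Xi_1|\le\eta$ and $\rRe G''\le\Xi_1''$. Now \eqref{null} contradicts \eqref{neg}. This proves \eqref{bar}.

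{\it Step iv)} Let $\ve\to0$ in \eqref{bar}, and then let $\varrho\to0$ and $h\downarrow H(x_1)$. We get $H\le H(x_1)$ on $\R^3$.
Since $x_1$ is arbitrary, $H$ is constant on $\R^3$.

Suppose that this constant is finite. Then some branch $\rRe G$ is constant on an open subset of $\R^3\setminus\Sigma$. There $\xi_1=0$, and
so $\na G=0$ by \eqref{null}. Hence the corresponding $T$ is constant, contrary to the assumption. Thus $H=-\infty$ on $\R^3$.
\end{proof}

\end{document}
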